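\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{pg}[thm]{\!\!}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\def\cB{\mathcal B}\def\cQ{\mathcal Q}\def\cO{\mathcal O}
\def\cX{\mathcal X}\def\cS{\mathcal S}\def\cH{\mathcal H}
\def\fa{\mathfrak a}

\title{The common kernel of Hecke operators for curves over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

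\begin{document}

\begin{abstract}
Let $X$ be a curve of genus at least $2$ over a $p$-adic field $F$. Etingof, Frenkel and Kazhdan conjectured that the Hecke operators at the points of $X(F)$ act on square integrable half-densities on the moduli space of $G$-bundles by compact operators whose common kernel is zero. We disprove this for $G=\PGL_n$, for every $n\geq2$, every $F$ and every $X$. We construct an infinite-dimensional space of compactly supported half-densities, supported on stable vector bundles, that is annihilated by all these operators.

We also determine how far the family of operators has to be enlarged if $X$ has a rational point. The operators attached to divisors of degree less than $n$ do not suffice. Those of degree $n$ do: every test half-density on a component of the moduli space is a finite linear combination of its Hecke transforms of degree $n$.
\end{abstract}

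\maketitle
\tableofcontents

\section*{Introduction}

\noindent
The analytic Langlands correspondence studies Hecke operators for a curve $X$ over a local field $F$. Over a finite field, a Hecke operator sums a function over the finitely many modifications of a bundle at a point. Over $F$, the modifications form a manifold, and the operator integrates a half-density over it. The spectral theory of these operators rests on a conjecture of Etingof, Frenkel and Kazhdan (\cite[Conj.\ 1.2]{EFK1}). It states that the operators $H_\lambda(x)$, where $x\in X(F)$ and $\lambda$ is a non-zero dominant coweight, extend to commuting compact normal operators on the Hilbert space of half-densities, and that
\begin{equation}\label{K}\tag{$K$}
 \bigcap_{\lambda,\,x}\ \ker H_\lambda(x)\ =\ 0 .
\end{equation}
Together, these assertions would decompose the Hilbert space into finite-dimensional joint eigenspaces.

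The conjecture is proved in \cite{EFK2} for $\PGL_2$ and the projective line with parabolic structures at rational points, over every local field. In that case, \eqref{K} holds because a multiple of the Hecke operator at $x$ tends to an invertible operator as $x$ approaches a parabolic point. A curve without parabolic points offers no such limit. For such curves, Hecke operators over $p$-adic fields are studied in \cite{BK} and \cite{BKPW}, where they are related to automorphic functions over finite rings.

In this paper, we show that the conjecture is false for $\PGL_n$ on every curve of genus at least $2$ over every $p$-adic field. There are two degenerate ways in which \eqref{K} can fail: the curve may have no rational point, or a $\PGL_n$-bundle may fail to come from a vector bundle and so admit no minuscule modification. Our result uses neither. The curve is arbitrary, and our half-densities live on a small ball of stable vector bundles. They make up a positive proportion of all half-densities of a given large level on this ball.

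The mechanism is the following. A rapidly oscillating half-density near a bundle $E$ has a frequency. This is a cotangent vector, and hence a Higgs field $\theta$ on $E$. The stationary points of a Hecke integral are the modifications that $\theta$ preserves, and these come from divisors on the spectral curve of $\theta$. A $p$-adic oscillatory integral without stationary points vanishes exactly once the frequency is large. So we need a spectral curve without divisors of small degree, and we obtain one from a division algebra over $F$. The principle that Hecke operators act on oscillating functions through spectral curves is known from the work of Braverman, Kazhdan and Polishchuk on nilpotent extensions of curves over finite fields (\cite{BKP}). This is the closest earlier work in method.

Hecke operators can also be attached to points over finite extensions of $F$ (cf.\ \cite{EFK3}). This raises the question which of them are needed to restore \eqref{K}. We find that the threshold is the degree $n$. We do not address the boundedness or the compactness of the operators. Both of our theorems are identities between integrals, and the disproof of the conjecture is unconditional.

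The paper has two parts. Part \ref{part1} contains the geometry. In section \ref{s_reminder}, we define an operator $H_D$ for a divisor $D$ and state the conjecture. In section \ref{s_charts}, we rewrite Hecke integrals in a chart of the stack of bundles. In section \ref{s_higgs}, we construct the Higgs field, and section \ref{s_examples} gives explicit spectral curves in rank $2$.

Part \ref{part2} contains the two theorems. In section \ref{s_vanishing}, we construct half-densities that are annihilated by all $H_D$ for which $\deg D$ lies below a given bound and is not divisible by $n$ (Theorem \ref{thm_vanishing}). This disproves the conjecture (Corollary \ref{cor_false}). In section \ref{s_inversion}, we recover a half-density from its Hecke transforms of degree $n$ (Theorem \ref{thm_inversion}), using Harish-Chandra's theorem on the density of orbital integrals.

\part{Hecke operators and Higgs fields}\label{part1}

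\section{Reminder on Hecke operators over local fields}\label{s_reminder}

\noindent
In this section, we recall the Hecke operators of \cite{EFK1} for $\PGL_n$. We define them by means of Quot schemes, so that the points of modification are allowed to collide.

\begin{pg}
Let $F$ be a finite extension of $\mathbb Q_p$, with integers $\cO$ and uniformizer $\varpi$. Let $X$ be a smooth projective geometrically irreducible curve over $F$ of genus $g\geq2$, with canonical bundle $K$. Fix $n\geq2$.

Let $\cB$ be the stack of $\PGL_n$-bundles on $X$. The stack of rank $n$ vector bundles maps smoothly onto $\cB$. We describe constructions on $\cB$ in terms of vector bundles; all of them are invariant under twists by line bundles. The canonical bundle $K_\cB$ has the fibre $\det\RHom(E,E)$ at $E$, up to a constant line.

Let $M\subset\cB$ be the dense open locus of geometrically stable bundles without non-trivial automorphisms. It is a smooth variety of dimension $r=(n^2-1)(g-1)$. Let $\cX\subset M(F)$ be the open subset of points that are represented by vector bundles. We denote by $\cS$ the space of locally constant, compactly supported sections of $|K_M|^{1/2}$ on $\cX$, and by $\cH$ its $L^2$-completion. This is a closed subspace of the Hilbert space of half-densities on $M(F)$.
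\end{pg}

\begin{pg}
For $m\geq1$, let $\cQ_m$ be the stack of inclusions $E\subset E'$ of rank $n$ bundles, up to a common twist, such that $T=E'/E$ has degree $m$. There are maps
$$ \alpha,\beta:\ \cQ_m\longrightarrow\cB\qquad\text{and}\qquad \delta:\ \cQ_m\longrightarrow X^{(m)} , $$
which send an inclusion to $E'$, to $E$ and to the divisor $D$ of its determinant, respectively. Note that $T$ is a quotient of $E'|_D$. Both $\alpha$ and $\beta$ are representable, smooth and proper, since their fibres are Quot schemes of torsion quotients. The relative tangent space of $\alpha$ is $\Hom(E,T)$. Let $\omega_\alpha$ be the relative canonical bundle of $\alpha$.

A rational function $t$ is a \emph{coordinate along $D$} if it is regular and \'etale along $D$ and embeds $D$ into $\mathbb A^1$. The divisors with this property form an open subset $S_t\subset X^{(m)}$. Every effective divisor of degree $m$ lies in some $S_t$.

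The following is a form of the isomorphism of Beilinson and Drinfeld (cf.\ \cite[Thm.\ 1.1]{EFK1}).
\end{pg}

\begin{lemma}\label{BD}
Over $\delta^{-1}(S_t)$, the coordinate $t$ determines an isomorphism
$$ \beta^*K_\cB\ \simeq\ \alpha^*K_\cB\otimes\omega_\alpha^{2} . $$
\end{lemma}

\begin{proof}
Write $[A,B]=\det\RHom(A,B)$. The sequence $0\to E\to E'\to T\to0$ gives
$$ [E',E']\ \simeq\ [E,E]\otimes[E,T]\otimes[T,E]\otimes[T,T] . $$
We have $[E,T]=\omega_\alpha^{-1}$. By Serre duality, $[T,E]\simeq[E,T\otimes K]$, which $dt$ identifies with $[E,T]$. The complex $\RHom(T,T)$ is represented by the commutator with $t$, acting on $\End_F H^0(T)$. Its two terms are equal, so $[T,T]$ is trivial. All these identifications work in families.
\end{proof}

\begin{pg}\label{def_hecke}
We call a divisor $D=\sum k_y\,y$ \emph{admissible} if $D\neq0$ and $0\leq k_y<n$ for all closed points $y$. Let $F_y$ be the residue field of $y$. We define
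$$ Y_D(E')\ =\ \bigl\{\,E\subset E'\ \bigm|\ E'/E\simeq\textstyle\bigoplus_y F_y^{\,k_y}\,\bigr\} . $$
This is a product of Weil restrictions of Grassmannians. Its normal bundle in $\alpha^{-1}(E')$ has the fibre $\Ext^1(T,T)$, which a coordinate along $D$ identifies with $\End(T)$. The determinant of $\End(T)$ is canonically trivial. Hence $\omega_\alpha$ restricts to the canonical bundle of $Y_D(E')$.

Let $\psi\in\cS$. By Lemma \ref{BD}, $\beta^*\psi$ is a density along the fibres of $\alpha$ with values in $\alpha^*|K_\cB|^{1/2}$, and it restricts to such a density on $Y_D(E')$. We extend it by zero outside $\beta^{-1}(\cX)$ and define
$$ H_D\psi\,(E')\ =\ \int_{Y_D(E')(F)}\beta^*\psi $$
at every $E'\in M(F)$ where the integral converges absolutely. A change of the coordinate multiplies $H_D$ by a positive constant. A modification does not change the generic fibre of a bundle, so $H_D\psi$ vanishes outside $\cX$.
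\end{pg}

\begin{lemma}\label{convergence}
Suppose that $D=kx$ with $x\in X(F)$, or that $\deg D<g$. Then there is a Zariski dense open subset of $M$ on which $H_D\psi$ converges absolutely for all $\psi\in\cS$.
\end{lemma}

\begin{proof}
For a subbundle $V\subset E$ of rank $j$, put $s(V,E)=j\deg E-n\deg V$. A general bundle $E'$ satisfies $s(V',E')\geq j(n-j)(g-1)$ for all subbundles $V'$ of rank $j$ (\cite{Lange}).

Let $E\in Y_D(E')$, let $V\subset E$ be a subbundle of rank $0<j<n$, and let $V'$ be its saturation in $E'$. Then
$$ s(V,E)\ =\ s(V',E')-j\deg D+n\deg(V'/V) . $$
This is non-negative if $\deg D\leq g-1$. If $D=kx$, then $\deg(V'/V)\geq\max\{0,j+k-n\}$. So $s(V,E)\geq j(n-j-k)$ if $j+k\leq n$, and $s(V,E)\geq(n-j)(j+k-n)$ otherwise.

In all cases, $E$ is semistable. Thus $Y_D(E')$ maps to the projective moduli space of semistable bundles, which contains $M$ as an open subset. The preimage of $\supp\psi$ in $Y_D(E')(F)$ is therefore compact.
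\end{proof}

\begin{pg}\label{conjecture}
For $x\in X(F)$, the operators $H_x,H_{2x},\dotsc,H_{(n-1)x}$ are, up to positive constants, the operators of \cite{EFK1} for the fundamental coweights of $\PGL_n$. Since $H_\lambda(x)H_\mu(x)=H_{\lambda+\mu}(x)$ (see \cite{EFK1}), every other $H_\lambda(x)$ is a product of these. So \cite[Conj.\ 1.2]{EFK1} implies the following two assertions.
\begin{enumerate}
 \item[(a)] The operators $H_{kx}$, for $x\in X(F)$ and $0<k<n$, are bounded on $\cH$.
 \item[(b)] Their common kernel in $\cH$ is zero.
\end{enumerate}
We say that $H_D$ is \emph{bounded} if the integral defines an $L^2$-bounded operator on those $\psi\in\cS$ that are supported in some fixed Zariski dense open subset of $M$. In this case, the integral converges absolutely almost everywhere for every $\psi\in\cS$, and it computes the bounded extension. Indeed, the integration is against a positive measure, and the complement of the open subset has measure zero in almost every $Y_D(E')(F)$. So we can exhaust the open subset by compact open sets, and apply monotone convergence to $|\psi|$ and dominated convergence to $\psi$.
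\end{pg}

\section{Charts}\label{s_charts}

\noindent
The stack $\cB$ is not separated, so the integrand of $H_D\psi$ need not have compact support. In this section, we express $H_D\psi$ as an average of integrals with compact support.

\begin{pg}\label{chart}
Fix $m$. Then $\cQ^\circ=\beta^{-1}(M)\subset\cQ_m$ is a variety that is proper over $M$. Choose a quasi-compact open substack of $\cB$ that contains $M$ and $\alpha(\cQ^\circ)$. It is of the form $[U/\GL_N]$ for a smooth scheme $U$ of finite type (cf.\ \cite{Wang}). Put
$$ Z\ =\ U\times_{\cB,\alpha}\cQ_m\qquad\text{and}\qquad Z^\circ\ =\ U\times_{\cB,\alpha}\cQ^\circ . $$
We keep the names $\alpha:Z\to U$, $\beta$ and $\delta$ for the induced maps. For $u\in U(F)$, we write $Y_D(u)\subset Z_u$ for the variety of paragraph \ref{def_hecke} inside the fibre over $u$.

Let $G=\GL_N(F)$, with a Haar measure $dh$. The map $Z^\circ\to\cQ^\circ$ is a $\GL_N$-torsor. By Hilbert's Theorem 90, $Z^\circ(F)\to\cQ^\circ(F)$ is a principal $G$-bundle. We denote it by $z\mapsto\bar z$. For the same reason, every $F$-point of $[U/\GL_N]$ comes from $U(F)$.
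\end{pg}

\begin{lemma}\label{cutoff}
Let $W_1,\dotsc,W_l\subset Z^\circ(F)$ be open subsets whose images cover a compact open subset $C\subset\cQ^\circ(F)$. Then there are non-negative functions $f_i\in C_c^\infty(W_i)$ such that
$$ \sum_i\ \int_G f_i(hz)\,dh\ =\ 1_C(\bar z)\qquad\text{for all }z\in Z^\circ(F). $$
Let $\eta$ be a locally constant half-density on a neighbourhood of $\beta(C)$, and let $D$ be admissible of degree $m$. Then
\begin{equation}\label{unfold}
 \int_{Y_D(u)(F)}1_C\cdot\beta^*\eta\ =\ \sum_i\ \int_G h^*\Bigl(\ \int_{Y_D(hu)(F)}f_i\cdot\beta^*\eta\ \Bigr)\,dh
\end{equation}
whenever the left hand side converges absolutely.
\end{lemma}

\begin{proof}
Decompose $C$ into disjoint compact open subsets $C_i$ such that $C_i$ lies in the image of a compact open subset $W'_i\subset W_i$. The function $v_i(\bar z)=\int_G1_{W'_i}(hz)\,dh$ is locally constant, and it is positive on $C_i$. Put $f_i(z)=1/v_i(\bar z)$ if $z\in W'_i$ and $\bar z\in C_i$, and $f_i(z)=0$ otherwise.

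This gives the first equation. Since $\beta^*\eta$ is $G$-invariant and $f_i\geq0$, equation \eqref{unfold} follows from Fubini's theorem. In it, $h^*$ is the identification of the fibres of $|K_\cB|^{1/2}$ at $hu$ and at $u$.
\end{proof}

\section{Higgs fields}\label{s_higgs}

\noindent
In this section, we construct a cotangent vector to $M$ for which no modification of degree $m$ is stationary unless $n$ divides $m$.

\begin{pg}\label{higgs_facts}
A \emph{Higgs field} on $E$ is a morphism $\theta:E\to E\otimes K$. By Serre duality, the trace free Higgs fields form the cotangent space of $M$ at $E$. The characteristic polynomial of $\theta$ is an element of $\bigoplus_{i=1}^nH^0(K^i)$. Every element of this space defines a \emph{spectral curve} $\Sigma$ in the total space of $K$, with a finite map $\rho:\Sigma\to X$ of degree $n$. We have $\rho_*\cO_\Sigma=\bigoplus_{i=0}^{n-1}K^{-i}$, so $\Sigma$ is geometrically connected.

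We use two known results over the algebraic closure $\overline F$. If $\Sigma$ is smooth, then the Higgs bundles with spectral curve $\Sigma$ are the direct images $\rho_*L$ of the line bundles $L$ on $\Sigma$ (\cite{BNR}). Further, a general bundle of given rank and degree is \emph{very stable}, which means that it has no non-zero nilpotent Higgs field (\cite{Laumon}).
\end{pg}

\begin{prop}\label{spectral}
There is a smooth spectral curve $\Sigma$ over $F$ such that the degree of every closed point of $\Sigma$ is divisible by $n$.
\end{prop}

\begin{proof}
Let $\Delta$ be a central division algebra of dimension $n^2$ over $F$. Consider $P=\Delta\otimes H^0(K)$ as an affine space. The reduced characteristic polynomial of $b\in P$ defines a spectral curve $\Sigma_b$. It consists of the pairs $(y,\zeta)$, with $y\in X$ and $\zeta\in K_y$, for which the reduced norm of $\zeta-b(y)$ vanishes.

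Over $\overline F$, identify $\Delta$ with the matrix algebra and trivialize $K$ locally. Since $K$ has no base points, the map $(b,y,\zeta)\mapsto\zeta-b(y)$ to $\Mat_n$ is smooth. The hypersurface $\det=0$ in $\Mat_n$ is smooth outside the matrices of rank at most $n-2$, and these have codimension $4$ in $\Mat_n$. The total space of $K$ has dimension $2$. So the locus where $\zeta-b(y)$ has rank at most $n-2$ does not dominate $P$.

By generic smoothness, there is a dense open subset of $P$ over which $\Sigma_b$ is smooth and $\zeta-b(y)$ has rank $n-1$ at every point of $\Sigma_b$. Choose $b\in P(F)$ in this subset.

Let $F'$ be the residue field of a closed point of $\Sigma_b$. Then $\Delta\otimes F'$ contains an element of rank $n-1$. The index of a central simple algebra divides the rank of each of its elements. So the index of $\Delta\otimes F'$ divides both $n-1$ and $n$. Therefore $F'$ splits $\Delta$, and $n$ divides $[F':F]$.
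\end{proof}

\begin{prop}\label{higgs}
There are a vector bundle $E_0$ that represents a point of $\cX$ and a trace free Higgs field $\theta$ on $E_0$ with the following property. If $E_0\subset E'$ is an inclusion of rank $n$ bundles over $F$ and $\theta(E')\subset E'\otimes K$, then $n$ divides $\deg(E'/E_0)$.
\end{prop}

\begin{proof}
Let $\Sigma$ be as in Proposition \ref{spectral}, and let $J$ be its Jacobian. The $L\in J$ for which $\rho_*L$ defines a point of $M$ form a Zariski open subset $J^\circ$.

We show that $J^\circ$ is not empty, following \cite{BNR}. Let $E$ be a very stable bundle over $\overline F$ that has the degree of $\rho_*\cO_\Sigma$ and defines a point of $M$. The characteristic polynomial
$$ \Hom(E,E\otimes K)\ \longrightarrow\ \bigoplus_{i=1}^nH^0(K^i) $$
is a weighted homogeneous map between vector spaces of the same dimension $n^2(g-1)+1$. Its fibre over $0$ is $\{0\}$. Hence it is finite and surjective. So $E\simeq\rho_*L$ for a line bundle $L$ on $\Sigma_{\overline F}$, which has degree $0$.

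The group $J(F)$ is a $p$-adic manifold of dimension $\dim J$, so it is Zariski dense in $J$. The obstruction to representing a point of $J(F)$ by a line bundle on $\Sigma$ lies in the Brauer group of $F$, and it is killed by the degree of any closed point of $\Sigma$. Multiplication by this degree is an isogeny of $J$. Thus the classes of line bundles on $\Sigma$ are Zariski dense, and one of them, say $L$, lies in $J^\circ$.

Let $E_0=\rho_*L$, and let $\theta$ be the trace free part of its tautological Higgs field $\theta'$. If $\theta$ preserves $E'$, then so does $\theta'$. In this case, $E'/E_0$ is the direct image of a sheaf of finite length on $\Sigma$. Its degree is then a sum of degrees of closed points of $\Sigma$.
\end{proof}

\begin{lemma}\label{derivative}
Let $E_0\subset E'$ be an inclusion whose divisor $D$ has a degree that is not divisible by $n$. Choose a basis of $E'|_D$. Then there are $c\in H^0(\cO_D)$ and $A\in\Mat_n(F)$ with $A^2=0$ such that $\theta$ does not vanish on the tangent vector at $a=0$ of the curve
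$$ a\ \longmapsto\ (1+a\,cA)\,E_0 . $$
Here $1+a\,cA$ acts on the subsheaves of $E'$ that contain $E'(-D)$.
\end{lemma}

\begin{proof}
Let $\widehat\cO$ be the completion of $\cO_X$ along $D$, and lift the basis to $E'\otimes\widehat\cO$. In this basis, $\theta$ is a matrix of meromorphic differentials. By Proposition \ref{higgs}, it has a pole.

Let $\Res$ be the sum of the traces to $F$ of the residues at the points of $D$. There is a $B\in\Mat_n(\widehat\cO)$ with $\Res\tr(\theta B)\neq0$. Since $\tr\theta=0$, we may assume that $\tr B=0$. The trace free matrices over $F$ are spanned by matrices of square zero, namely by $e_{ij}$ and $e_{ii}-e_{jj}+e_{ij}-e_{ji}$ for $i\neq j$. So we may assume that $B=cA$ with $c\in\widehat\cO$ and $A^2=0$.

The bundle $(1+aB)E_0$ is obtained from $E_0$ by changing the gluing along $D$ by $1+aB$. Up to sign, its Kodaira--Spencer class is the class of the principal part of $B$, viewed as a meromorphic endomorphism of $E_0$. The Serre pairing of this class with $\theta$ is $\pm\Res\tr(\theta B)\neq0$.
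\end{proof}

\section{Examples}\label{s_examples}

\noindent
In rank $2$, the spectral curves of Proposition \ref{spectral} can be written down.

\begin{eg}[arbitrary genus]
Let $F(\sqrt\nu)$ be the unramified quadratic extension of $F$. The quaternion algebra with generators $i,j$ and relations $i^2=\nu$, $j^2=\varpi$ and $ij=-ji$ is a division algebra. For $\omega_1,\omega_2\in H^0(K)$, the element $b=i\omega_1+j\omega_2$ has the spectral curve
$$ \zeta^2\ =\ \nu\,\omega_1^2+\varpi\,\omega_2^2 . $$
It is smooth if the right hand side has simple zeros. It then maps to the anisotropic conic $w^2=\nu u^2+\varpi v^2$, so it has no point of odd degree. In particular, a Higgs field with this spectral curve has no rational eigenline at any $x\in X(F)$.
\end{eg}

\begin{eg}[genus two]
Let $X$ be given by $y^2=f(x)$, where $f$ is separable of degree $6$ and prime to $\nu+\varpi x^2$. With $\omega_1=dx/y$ and $\omega_2=x\,dx/y$, we obtain the smooth curve of genus $5$ with the affine equations
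$$ y^2=f(x),\qquad w^2=\nu+\varpi x^2 . $$
\end{eg}

\part{Applications to the common kernel}\label{part2}

\section{Divisors whose degree is not divisible by $n$}\label{s_vanishing}

\noindent
In this section, we show that half-densities which oscillate in a direction close to $\theta$ are annihilated by the Hecke operators.

\begin{pg}
Let $E_0$ and $\theta$ be as in Proposition \ref{higgs}. Choose analytic coordinates $e=(e_1,\dotsc,e_r)$, centred at $E_0$, on an open neighbourhood $B_0\subset\cX$ of $E_0$. Write $\theta=\xi_0\cdot de$ with $\xi_0\in F^r$. Let $\chi$ be an additive character of $F$ that is trivial on $\cO$ but not on $\varpi^{-1}\cO$. For $\xi\in F^r$, we define the half-density
$$ \eta_\xi\ =\ \chi(\xi\cdot e)\ |de_1\dotsm de_r|^{1/2} $$
on $B_0$. If $B\subset B_0$ is a ball, then $1_B\,\eta_\xi\in\cS$.
\end{pg}

\begin{thm}\label{thm_vanishing}
Let $d\geq1$. There are a ball $B\subset B_0$ around $E_0$, a neighbourhood $\Xi$ of $\xi_0$ and a constant $R$ with the following property. Let $\xi\in\Xi$, and let $\lambda\in F$ with $|\lambda|\geq R$. Let $D$ be an admissible divisor whose degree is at most $d$ and is not divisible by $n$. Then
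$$ H_D\bigl(1_B\,\eta_{\lambda\xi}\bigr)\ =\ 0 $$
at every point where the integral converges absolutely.
\end{thm}

\begin{proof}
Fix $m\leq d$ that is not divisible by $n$, and use the notation of paragraph \ref{chart}. We shall find a neighbourhood $\Xi$ such that every sufficiently small ball $B$ admits a constant $R$ that works for all $D$ of degree $m$. This suffices because there are only finitely many $m$. We begin with a local statement.

\begin{lemma}\label{local}
Let $z_0\in Z^\circ(F)$ with $\beta(z_0)=E_0$. There are a compact open neighbourhood $W\subset\beta^{-1}(B_0)$ of $z_0$ and a neighbourhood $\Xi$ of $\xi_0$ such that every $f\in C_c^\infty(W)$ admits a constant $R$ with
$$ \int_{Y_D(u)(F)}f\cdot\beta^*\eta_{\lambda\xi}\ =\ 0 $$
for all $u\in U(F)$, all admissible $D$ of degree $m$, all $\xi\in\Xi$ and all $|\lambda|\geq R$.
\end{lemma}

\begin{proof}
The point $z_0$ is represented by an inclusion $E_0\subset E'$ of vector bundles. Let $u_0=\alpha(z_0)$ and $D_0=\delta(z_0)$; the divisor $D_0$ need not be admissible. Let $c$ and $A$ be as in Lemma \ref{derivative}.

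On an \'etale neighbourhood of $(u_0,D_0)$ in $U\times X^{(m)}$, with residue field $F$, the universal $\PGL_n$-bundle lifts to a vector bundle that extends $E'$. After shrinking the neighbourhood, the basis of $E'|_{D_0}$ and the function $c$ extend over the universal divisor. The automorphisms $1+a\,cA$ then define an action of the additive group on the pullback of $Z$. This gives an analytic action $(a,z)\mapsto a*z$ of $F$ on the preimage in $Z(F)$ of a neighbourhood of $(u_0,D_0)$. It preserves $\alpha$, $\delta$ and the isomorphism class of $T$. So it preserves each $Y_D(u)$, together with the trivialization of the determinant of its normal bundle.

Consider the analytic function
$$ \phi(a,z,\xi)\ =\ \xi\cdot e\bigl(\beta(a*z)\bigr) $$
near $(0,z_0,\xi_0)$. By Lemma \ref{derivative}, $\kappa=|\partial_a\phi(0,z_0,\xi_0)|$ is not zero. Let $t$ be a coordinate along $D_0$. Choose compact open neighbourhoods $W$ of $z_0$ and $\Xi$ of $\xi_0$ such that $\delta(W)\subset S_t$, such that $\phi$ is defined near $\{0\}\times W\times\Xi$, and such that $\gamma(z,\xi)=\partial_a\phi(0,z,\xi)$ has absolute value $\kappa$ on $W\times\Xi$.

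Now let $f$ be given. By compactness, every sufficiently small non-zero ideal $\fa\subset\cO$ has the following two properties.
\begin{enumerate}
 \item[(i)] The group $\fa$ preserves $W$ and the locally constant fibrewise density $f\cdot\beta^*\eta_0$.
 \item[(ii)] For all $a,a'\in\fa$, $z\in W$ and $\xi\in\Xi$,
 $$ \bigl|\phi(a,z,\xi)-\phi(a',z,\xi)-\gamma(z,\xi)(a-a')\bigr|\ \leq\ \kappa\,|\varpi|\,|a-a'| . $$
\end{enumerate}
By (ii), the map $a\mapsto\phi(a,z,\xi)$ is a bijection from $\fa$ onto a coset of $\gamma(z,\xi)\fa$, and it multiplies distances by $\kappa$. So it carries the Haar measure to a multiple of the Haar measure. The fractional ideal $\gamma(z,\xi)\fa$ does not depend on $z$ and $\xi$. Choose $R$ such that $\lambda\gamma(z,\xi)\fa\not\subset\cO$ for $|\lambda|\geq R$. For such $\lambda$,
$$ \int_\fa\chi\bigl(\lambda\,\phi(a,z,\xi)\bigr)\,da\ =\ 0\qquad\text{for all }z\in W\text{ and }\xi\in\Xi . $$
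By (i), we may average the integral of the lemma over $\fa$. This yields
$$ \int_{Y_D(u)(F)}f\cdot\beta^*\eta_{\lambda\xi}\ =\ \frac1{\operatorname{vol}\fa}\int_{Y_D(u)(F)}\Bigl(\int_\fa\chi\bigl(\lambda\,\phi(a,z,\xi)\bigr)\,da\Bigr)\,f\cdot\beta^*\eta_0\ =\ 0 , $$
which proves the lemma.
\end{proof}

The fibre of $\beta:\cQ^\circ(F)\to M(F)$ over $E_0$ is compact. So it is covered by the images of finitely many neighbourhoods $W_1,\dotsc,W_l$ as in Lemma \ref{local}. Let $\Xi$ be the intersection of the corresponding neighbourhoods of $\xi_0$.

Since $\beta$ is proper, these images cover the compact open set $C=\beta^{-1}(B)$ for every sufficiently small ball $B$. Let $f_1,\dotsc,f_l$ be the functions of Lemma \ref{cutoff} for $C$. Let $R$ be the largest of the constants that Lemma \ref{local} attaches to them.

Apply equation \eqref{unfold} to $\eta=\eta_{\lambda\xi}$. Its left hand side is $H_D(1_B\,\eta_{\lambda\xi})(u)$, and every inner integral on its right hand side vanishes. A bundle outside $[U/\GL_N]$ has no modification of degree $m$ in $M$, so the integral is zero there as well. This completes the proof of the theorem.
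\end{proof}

\begin{pg}\label{proportion}
The theorem yields a positive proportion of all half-densities on $B$. Rescale the coordinates and $\theta$ such that $e(B)=\cO^r$ and $\xi_0\in\cO^r$, and shrink $\Xi$ to $\xi_0+\varpi^k\cO^r$ for some $k\geq0$. Let $\cS_j(B)$ be the space of half-densities $f(e)\,|de_1\dotsm de_r|^{1/2}$ on $B$ for which $f$ factors through $(\cO/\varpi^j)^r$.

The half-densities $1_B\,\eta_\xi$ with $\xi\in\varpi^{-j}\cO^r/\cO^r$ form an orthogonal basis of $\cS_j(B)$. For large $j$, the theorem applies to all of them with $\xi\in\varpi^{-j}\Xi$. These span a subspace of dimension
$$ |\varpi|^{kr}\cdot\dim\cS_j(B) . $$
\end{pg}

\begin{cor}\label{cor_false}
For every $p$-adic field $F$, every curve $X$ of genus $g\geq2$ over $F$ and every $n\geq2$, there is an infinite-dimensional space of $\psi\in\cS$ such that
$$ H_{kx}\,\psi\ =\ 0\quad\text{almost everywhere, for all }x\in X(F)\text{ and }0<k<n . $$
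In particular, \cite[Conj.\ 1.2]{EFK1} is false for $X$ and $\PGL_n$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm_vanishing} with $d=n-1$, together with paragraph \ref{proportion}. The integrals converge almost everywhere by Lemma \ref{convergence}.

If the conjecture were true, then assertion (a) of paragraph \ref{conjecture} would hold. As explained there, the bounded extensions would be given by the integrals on all of $\cS$. So they would annihilate the above space, contrary to assertion (b).
\end{proof}

\begin{rem}
The constant $R$ in Theorem \ref{thm_vanishing} does not depend on $D$. This uniformity is the reason for working on the whole Quot scheme. The varieties $Y_D(E')$ degenerate when points of $D$ collide, but the action of the additive group in Lemma \ref{local} extends across the degeneration.
\end{rem}

\section{Divisors of degree $n$}\label{s_inversion}

\noindent
If $x\in X(F)$, then the inclusion $E'(-x)\subset E'$ has degree $n$, and it is preserved by every Higgs field. In this section, we show that the contribution of this single point can be isolated. The reason is that, near $nx$, the map $\delta$ is modelled on the characteristic polynomial of an $n\times n$ matrix.

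\begin{pg}\label{HC}
Fix Haar measures $dA$ on $\Mat_n(F)$ and $dP$ on the space of monic polynomials of degree $n$. Let $k\in C_c^\infty(\Mat_n(F))$. Over the separable polynomials, the direct image of $k(A)\,dA$ under the characteristic polynomial has the form $J_P(k)\,dP$, where $J_P(k)$ is locally constant in $P$. The matrices with a separable characteristic polynomial $P$ form a single conjugacy class, and $J_P$ is the integral over this class with respect to an invariant measure.

We use Harish-Chandra's density theorem (\cite[Thm.\ 3.1]{HC}): if all regular semisimple orbital integrals of $k$ vanish, then every conjugation invariant distribution vanishes on $k$. In particular, $k(0)=0$ in this case.
\end{pg}

\begin{thm}\label{thm_inversion}
Let $x\in X(F)$, and let $\Omega$ be a neighbourhood of $nx$ in $X^{(n)}(F)$. Let $\psi\in\cS$ be supported in one connected component of $M$. Then there are reduced divisors $D_1,\dotsc,D_l\in\Omega$ and constants $c_1,\dotsc,c_l\in\mathbb C$ such that
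$$ \psi\ =\ \sum_{i=1}^l c_i\,H_{D_i}\psi $$
at every point where the integrals converge absolutely.
\end{thm}

\begin{proof}
We use the notation of paragraph \ref{chart} with $m=n$. Let $t$ be a local parameter at $x$. The map that sends $D\in S_t$ to the characteristic polynomial of $t$ on $H^0(\cO_D)$ is \'etale. We shrink $\Omega$ to a compact open subset of $S_t(F)$ on which this map is injective, and we identify divisors in $\Omega$ with their polynomials.

The set $C=\beta^{-1}(\supp\psi)\cap\delta^{-1}(\Omega)$ is compact and open in $\cQ^\circ(F)$. Let $f$ be the function that Lemma \ref{cutoff} attaches to $C$ and the single open set $Z^\circ(F)$. It is supported over $C$. For $u\in U(F)$, let $\sigma_u$ be the restriction of $f\cdot\beta^*\psi$ to $Z_u(F)$. This is a locally constant density with compact support and with values in the line $|K_\cB|_u^{1/2}$.

For a reduced $D\in\Omega$, the fibre of $\delta$ in $Z_u$ is $Y_D(u)$, and $\delta$ is smooth along it. We normalize $H_D$ by using $dP$ to trivialize the determinant of the normal bundle of $Y_D(u)$. This changes $H_D$ by a positive constant. Over the reduced divisors, we then have
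$$ \delta_*\sigma_u\ =\ I_u(D)\,dP\qquad\text{where}\qquad I_u(D)\ =\ \int_{Y_D(u)(F)}f\cdot\beta^*\psi . $$

Let $z_u\in Z_u(F)$ be the point $E'(-x)\subset E'$. The parameter $t$ identifies the tangent space of $Z_u$ at $z_u$ with the endomorphism algebra of the fibre of $E'$ at $x$. The determinant of this space is canonically trivial, so we can regard $\sigma_u(z_u)$ as an element of $|K_\cB|_u^{1/2}$.

The inclusions $E'(-x)\subset E'$ form a common section of $\alpha$ and $\beta$. Along it, Lemma \ref{BD} gives an automorphism of $K_\cB$, that is, an invertible function on $\cB$. Such a function is constant on each connected component because the moduli space of semistable bundles is projective. Hence there is a constant $\kappa>0$ with
\begin{equation}\label{vertex}
 \sigma_u(z_u)\ =\ \kappa\,f(z_u)\,\psi(u)
\end{equation}
for all $u$, where $\psi$ is extended by zero. The main step is the following lemma.

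\begin{lemma}\label{germ}
There are reduced divisors $D_1,\dotsc,D_l\in\Omega$ and constants $c'_1,\dotsc,c'_l$ such that $\sigma_u(z_u)=\sum_ic'_i\,I_u(D_i)$ for all $u\in U(F)$.
\end{lemma}

\begin{proof}
The density $\sigma_u$ vanishes for $u$ outside a compact set, all of whose points are represented by vector bundles. Cover this set by finitely many disjoint compact open subsets of $U(F)$. We choose them so small that, on each of them, $|K_\cB|^{1/2}$ is trivialized and the universal bundle lifts to a vector bundle, as in the proof of Lemma \ref{local}. Let $U_0$ be their union.

Let $Z'$ be the space of pairs that consist of a point of $Z(F)$ over $U_0\times\Omega$ and a basis of the $n$-dimensional vector space $H^0(T)$. It is a principal $\GL_n(F)$-bundle over its image in $Z(F)$. Let $\tau:Z'\to\Mat_n(F)$ be the matrix of multiplication by $t$. Its characteristic polynomial is the one given by $\delta$.

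The map $(\alpha,\tau):Z'\to U_0\times\Mat_n(F)$ is a submersion. Indeed, a first order deformation of the matrix defines a deformation of the sheaf $T$, because $t$ is \'etale. The surjection $E'\to T$ lifts to any deformations of $E'$ and $T$, because $E'$ is locally free and $T$ has finite support.

As in Lemma \ref{cutoff}, choose $f'\in C_c^\infty(Z')$ whose integral over each $\GL_n(F)$-orbit above $\supp f$ is $1$. Let $\sigma'_u$ be the density on $Z'_u$ that is the product of $f'$, of $\sigma_u$ and of the Haar measure along the orbits. Its direct image on $Z_u(F)$ is $\sigma_u$. Since $(\alpha,\tau)$ is a submersion, we can write
$$ \tau_*\sigma'_u\ =\ k_u(A)\,dA , $$
where $(u,A)\mapsto k_u(A)$ is locally constant with compact support. Therefore the functions $k_u$ span a finite-dimensional subspace $V\subset C_c^\infty(\Mat_n(F))$.

The direct images of $k_u(A)\,dA$ and of $\sigma_u$ on the space of polynomials agree. Hence
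$$ J_D(k_u)\ =\ I_u(D)\qquad\text{for all reduced }D\in\Omega , $$
and $J_P(k_u)=0$ for all separable $P\notin\Omega$.

If $t$ annihilates $T$, then $T$ is an $n$-dimensional quotient of the fibre of $E'$ at $x$, so $E=E'(-x)$. Thus $\tau^{-1}(0)\cap Z'_u$ is the single orbit above $z_u$. Along this orbit, the differential of $\tau$ identifies the tangent space of $Z_u$ at $z_u$ with $\Mat_n(F)$. Up to sign, it does so by writing an endomorphism in the chosen basis. Since $dA$ is invariant under conjugation, we conclude that
$$ k_u(0)\ =\ \kappa'\,\sigma_u(z_u) $$
for a constant $\kappa'>0$ that does not depend on $u$.

By paragraph \ref{HC}, the linear form $k\mapsto k(0)$ vanishes on the common kernel in $V$ of the forms $J_D$, where $D\in\Omega$ is reduced. Since $V$ has finite dimension, this form is a linear combination of finitely many $J_D$ on $V$. Evaluation at $k_u$ proves the lemma.
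\end{proof}

Let $u\in U(F)$ represent a point of $\cX$ at which all $H_{D_i}\psi$ converge absolutely. Note that $z_{hu}=hz_u$. Equation \eqref{unfold}, Lemma \ref{germ} and equation \eqref{vertex} give
$$ \sum_ic'_i\,H_{D_i}\psi(u)\ =\ \int_Gh^*\bigl(\sigma_{hu}(hz_u)\bigr)\,dh\ =\ \kappa\,\psi(u)\int_Gf(hz_u)\,dh . $$
If $\psi(u)\neq0$, then $\bar z_u\in C$ and the last integral is $1$. So the theorem holds with $c_i=c'_i/\kappa$.
\end{proof}

\begin{cor}
Suppose that $X(F)\neq\emptyset$ and that $H_D$ is bounded for all admissible $D$ of degree at most $n$. Then
$$ \dim\bigcap_{\deg D<n}\ker H_D\ =\ \infty\qquad\text{and}\qquad\bigcap_{\deg D=n}\ker H_D\ =\ 0 $$
in $\cH$.
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{thm_vanishing} and paragraphs \ref{conjecture} and \ref{proportion}.

By Theorem \ref{thm_inversion}, the sum of the images of the operators of degree $n$ contains $\cS$. So it is dense, and the adjoint operators have no common kernel. The adjoint of $H_D$ is given, up to a positive constant, by the same correspondence with the roles of $\alpha$ and $\beta$ exchanged. Dualizing $E\subset E'$ gives an inclusion $(E')^\vee\subset E^\vee$ with an isomorphic cokernel. Hence the unitary involution of $\cH$ induced by $E\mapsto E^\vee$ conjugates $H_D$ into a multiple of its adjoint. This proves the second statement.
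\end{proof}

\begin{rem}
The boundedness hypothesis in the last corollary serves only to pass from $\cS$ to $\cH$. It is not used in Theorems \ref{thm_vanishing} and \ref{thm_inversion} or in Corollary \ref{cor_false}. If $g>n$, then all integrals of degree at most $n$ converge on a Zariski dense open subset of $M$ by Lemma \ref{convergence}.
\end{rem}

\end{document}
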